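\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\A{\mathbb{A}}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\rO{\mathrm{O}}\def\bs{\backslash}\def\bK{\mathbf{K}}
\def\cA{\mathcal{A}}\def\cS{\mathcal{S}}\def\cR{\mathcal{R}}\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\fa{\mathfrak{a}}\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\fm{\mathfrak{m}}
\def\tG{\widetilde{G}}\def\tM{\widetilde{M}}\def\tpi{\widetilde{\pi}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\disp}{disp}\DeclareMathOperator{\hgt}{ht}
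\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On the Weyl law for self-dual cuspidal representations of $\GL_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weyl law for self-dual cuspidal automorphic representations of $\GL_N$ over $\Q$ that are spherical at infinity, for every $N$ and every level. The main term has order $t^d$, and the remainder is $O(t^{d-1+\varepsilon})$. The central character may be prescribed, and Hecke operators may be inserted at a polynomial cost. We compute the leading constant at level one and deduce symplectic and orthogonal Sato--Tate laws. The proof uses the twisted trace formula without stabilizing it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Counting cusp forms by their Laplace eigenvalue is one of the oldest uses of the trace formula. For $\GL_N$, the Weyl law is due to M\"uller \cite{Mul07}, the remainder estimate to Lapid--M\"uller \cite{LM09}, and the versions with Hecke operators to Matz--Templier \cite{MT21} and Finis--Matz \cite{FM21}. For $N\ge3$, the self-dual forms are too few to be visible in these theorems. Write $N=2n$ or $2n+1$. Using descent and Arthur's classification \cite{Art13}, Kala \cite{Kal14} showed that the number of self-dual forms of fixed level and eigenvalue at most $t^2$ lies between two constant multiples of $t^{n^2+n}$. He obtained an asymptotic formula, without a remainder estimate, when $N$ is even and the level is one, and he suggested the twisted trace formula for the general case. The analytic foundations for this were recently supplied by M\"uller--Wakatsuki \cite{MW26} and Wakatsuki \cite{Wak26}; both papers name the self-dual Weyl law as an application under investigation. Here we prove that law for all $N$ and all levels, with Hecke operators and with a remainder of H\"ormander's quality up to $t^\varepsilon$.

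We work over $\Q$. Let $N\ge2$, and let $\omega$ be an even Dirichlet character with $\omega^2=1$. Let $\cF$ be the set of self-dual cuspidal representations $\pi$ of $\GL_N(\A)$ with central character $\omega$ and with an $\rO(N)$-fixed vector. Then $\pi_\infty$ is induced from characters $|\cdot|^{i\lambda_1},\dots,|\cdot|^{i\lambda_N}$, and we put $\cF(t)=\{\pi\in\cF\mid\sum_j\lambda_j^2\le t^2\}$. If $N=2$ and $\omega\ne1$, all members of $\cF$ are dihedral, and there are $O(t)$ of them in $\cF(t)$ at a fixed level. Three cases remain:
\[
\begin{array}{lll}
\text{(I)}& N=2n,\ \omega=1,& d=n^2+n;\\
\text{(II)}& N=2n+1,& d=n^2+n;\\
\text{(III)}& N=2n\ge4,\ \omega\ne1,\qquad& d=n^2.
\end{array}
\]

Our results are Theorems~\ref{thm:weyl} and~\ref{thm:const}. The first says that, for every $\phi\in C_c^\infty(\GL_N(\A_f))$,
\[
\sum_{\pi\in\cF(t)}\tr\pi_f(\phi)=c(\phi)\,t^d+O(t^{d-1+\varepsilon}),
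\]
with polynomial dependence on the unramified part of $\phi$. The traces are ordinary traces, so no signs enter the count. In particular, for every open compact subgroup $K$,
\begin{equation}\label{eq:kala}
\sum_\omega\sum_{\pi\in\cF(t)}\dim\pi_f^K=c_K\,t^{n^2+n}+O(t^{n^2+n-1+\varepsilon}),\qquad c_K>0.
\end{equation}
The exponent cannot be lowered in general, since for $N=2$ there is a second term of order $t\log t$. We also count spectral parameters in dilates of a general domain, with a power saving.

The second theorem describes $c(\phi)$. At level one, the leading constants are
\begin{equation}\label{eq:const}
c_{2n}=\frac{2^{1-2d}}{\pi^d\,(d/2)!}\prod_{k=1}^n(k-1)!\,\zeta(2k),\qquad c_{2n+1}=2^{-n}c_{2n},\qquad d=n^2+n.
\end{equation}
The Satake parameters at large primes $p$ are distributed like Haar-random elements of $\mathrm{USp}(N)$ in case (I), and of $\{g\in\rO(N)\mid\det g=\omega(p)\}$ in cases (II) and (III).

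On a compact manifold, the asymptotics of a twisted trace come from the fixed-point sets of largest dimension \cite{Don76}. This gives the right answer in case (I) only. In case (II), the Eisenstein series induced from $\GL_{2n}\times\GL_1$ contribute at the same order as the cusp forms, and we show that they cancel one of the three Euler products in the geometric main term. In case (III), the largest fixed-point sets contribute nothing, and a non-semisimple class has to be kept in the main term.

The proof adapts the wave equation method \cite{Hor68}. The approximation theorem of \cite{Wak26} holds for an open cone of truncation parameters, so we can average over the parameter and obtain a geometric side with smooth weights. We do not expand it into weighted orbital integrals. We estimate it through the displacement functions of rational bilinear forms on the symmetric space. The twisted wave trace then turns out to have no singularities at small nonzero times, essentially because a normal nilpotent matrix is zero. The cancellation in case (II) is deduced from the large sieve of Thorner--Zaman \cite{TZ21}.

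Self-dual representations have been counted in other aspects. Takanashi--Wakatsuki \cite{TW} treat twisted traces in the level aspect under local conditions. Dalal--Gerbelli-Gauthier \cite{DGG} treat the weight aspect, and the idea of using Rogawski's theorem \cite{Rog88} to remove the signs from a twisted trace appears in their work. Our formulation of the Sato--Tate law follows \cite{ST16}. We make no use of \cite{Art13} or of the twisted weighted fundamental lemma, recently treated in \cite{HD26}. In case (I), we do not count the forms of orthogonal type separately.

The sections are arranged as follows. Section~\ref{sec:prel} contains notation and some local and elementary lemmas. The geometric side is estimated in \S\ref{sec:geom}. We bound the spectral side and prove the Weyl law in \S\ref{sec:weyl}, and we study the leading coefficient in \S\ref{sec:const}.

\section{Preliminaries}\label{sec:prel}

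We fix $(N,\omega)$ in one of the cases (I)--(III), and regard $\omega=\prod\omega_p$ as an idele class character. The letters $A$ and $c$ denote large and small positive constants depending only on $N$, which may change from line to line. We write $A_k$ or $A_\varepsilon$ for an exponent that also depends on $k$ or $\varepsilon$.

\subsection{Bilinear forms and the symmetric space}

\begin{itemize}
\item $G=\GL_N$, $\Gamma=G(\Z)$, and $\bK=\prod_p\bK_p=G(\widehat\Z)$. Standard parabolic subgroups are block upper triangular. We put $i'=N+1-i$ and $g^{-T}=(g^T)^{-1}$.
\item $\theta(g)=w_0g^{-T}w_0^{-1}$, where $w_0$ is antidiagonal with alternating entries $\pm1$, and $\tG=G\theta\subset G\rtimes\langle\theta\rangle$.
\item We identify $\gamma=g\theta$ with the bilinear form $B=gw_0$. Then $x^{-1}\gamma x$ corresponds to $x^{-1}Bx^{-T}$, we have $\gamma^2=\pm BB^{-T}$, and $\Ad(\gamma)U=-BU^TB^{-1}$.
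\item The Jordan decomposition is always written $\gamma=\sigma e^U$, with $\sigma$ semisimple and $U$ nilpotent.
\item $X=G(\R)/\R_{>0}\rO(N)$, with base point $o$. Its tangent space at $o$ is the space $\fp$ of traceless symmetric matrices. We use the norm $|Y|^2=\tr Y\overline{Y}^T$ on matrices, and put $|U|_x=|x^{-1}Ux|$.
\item $\gamma\in\tG(\R)$ acts on $X$ by the isometry $xo\mapsto Bx^{-T}o$. Put $\disp_\gamma(x)=\dist(x,\gamma x)$.
\item If $P=MN_P$ is a $\theta$-stable standard parabolic subgroup, put $\tM=M\theta$, $X_M=M(\R)o$, and $\Gamma_M=M(\Z)$. For $x\in X_M$, put $\hgt(x)=\dist(\Gamma_Mx,o)$.
\item For an integer $D\ge2$, $\cG_M(D)$ is the set of $B\in\tM(\Q)$ such that $DB$ and $DB^{-1}$ are integral.
\end{itemize}
The groups $\rO(N)$ and $\bK$ have volume one, and the measure on $G(\R)/\R_{>0}$ induces the Riemannian volume on $X$. An integral over $\Gamma_M\bs X_M$ means an integral over $\Gamma_M\bs M(\R)/\R_{>0}$.

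Let $\cA$ and $\cS$ be the classes of alternating and of symmetric forms in $\tG$. Let $\cR$ be the class of forms whose symmetric part has rank one. Thus $B\in\cR$ has the shape
\[
B=E+z\,vv^T,\qquad E^T=-E,\quad z\ne0,\quad v\ne0,
\]
and the square class $z(B)$ of $z$ determines its orbit. If $N$ is odd, $B$ is equivalent to the sum of a symplectic form and $(z)$, and is semisimple. If $N$ is even, $\cR$ consists of the $\sigma e^U$ with $\sigma\in\cA$ and $\operatorname{rank}U=1$. The \emph{main classes} are $\cA$ in case (I), $\cS$ and $\cR$ in case (II), and all three in case (III).

\subsection{Spectral parameters and twisted traces}

For $\pi\in\cF$, regard $\lambda_\pi=\diag(\lambda_1,\dots,\lambda_N)$ as an element of $\fp_\C$. Its imaginary part is bounded. Put $\nu(\xi)=(\tr\xi^2)^{1/2}$ and $\nu_\pi=\nu(\lambda_\pi)$, so that the Laplace eigenvalue is $\nu_\pi^2+|\rho|^2$. For $\mu\in\R^n$, let $\iota(\mu)\in\fp$ be diagonal with entries $\pm\mu_j$, and a zero if $N$ is odd. By self-duality, $\operatorname{Re}\lambda_\pi$ is conjugate to some $\iota(\mu_\pi)$. Let $\beta(\mu)$ be the multiple of
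\[
\prod_{i<j}|\mu_i^2-\mu_j^2|\prod_i|\mu_i|\quad\text{in cases (I), (II)},\qquad\prod_{i<j}|\mu_i^2-\mu_j^2|\quad\text{in case (III)}
\]
whose integral over $\{|\iota(\mu)|\le t\}$ is $t^d$. For a function $h$ on $\fp$, set
\[
V(h)=\int_{\R^n}h(\iota(\mu))\beta(\mu)\,d\mu.
\]

A generic self-dual irreducible representation $\pi$ of $G(\Q_p)$ or $G(\R)$ has a unique extension $\tpi$ for which $\tpi(\theta)$ fixes the standard Whittaker functional. The operator $\tpi(\theta)$ fixes a spherical vector. At $p$, this holds because the spherical Whittaker function is nonzero at $1$. At infinity, the inducing character can be taken $\theta$-invariant, and then $f\mapsto f\circ\theta$ preserves Jacquet's integral. On a self-dual cuspidal representation, $\varphi\mapsto\varphi\circ\theta$ preserves the Whittaker coefficient, so it is the tensor product of these local operators.

\begin{lemma}\label{lem:pw}
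\begin{enumerate}[(1)]
\item For $\phi\in C_c^\infty(G(\Q_p))$, there is $\tau\in C_c^\infty(\tG(\Q_p))$ such that $\tr\tpi(\tau)=\tr\pi(\phi)$ for all generic self-dual $\pi$.
\item Let $\tau\in C_c^\infty(\tG(\Q_p))$, and let $\chi$ be a character of $\Q_p^\times$ with $\chi^2=1$. There is a test function $\tau'$ on twisted $\GL_{N-1}(\Q_p)$ such that $\tr\tpi(\tau')=\tr\widetilde{\pi\times\chi}(\tau)$ for all unitary generic self-dual $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider multisets $\fm$ of essentially square-integrable representations, of total rank $N$, that are stable under the contragredient. Write $\fm=\{\pi_1,\pi_1^\vee,\dots,\pi_a,\pi_a^\vee\}\cup\fm_0$, where the members of $\fm_0$ are self-dual and distinct. Let $\pi_0$ be their product, and form the induced representation
\[
I(\fm)=\pi_1\times\dots\times\pi_a\times\pi_0\times\pi_a^\vee\times\dots\times\pi_1^\vee.
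\]
Normalize the induced action of $\theta$ to fix the Whittaker functional, and let $\Theta_\fm$ be the twisted character. When the $\pi_i$ $(i\ge1)$ are twisted by $|\det|^{s_i}$, the value $\Theta_\fm(\tau)$ is a Laurent polynomial in the $p^{s_i}$. If all the $\pi_i$ are unitary, $I(\fm)$ is irreducible, and $\Theta_\fm$ does not depend on how $\fm$ was written. By Zariski density, this is true for all $\fm$. We may therefore take $I(\fm)$ to be a standard module. The Langlands classification shows that the $\Theta_\fm$ form a basis of the span of the irreducible twisted characters.

Rogawski's theorem \cite{Rog88} states that a linear form on this span is evaluation at a test function if two conditions hold. It must be supported on finitely many Bernstein components. It must also be a regular function on every family obtained by inducing the $\theta$-invariant unramified twists of an irreducible twisted representation of a $\theta$-stable standard Levi subgroup. Expand the inducing representation in standard modules. On each connected component, the family becomes a fixed linear combination of families $\Theta_\fm$ with varying $s_i$. Hence the linear forms
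\[
\Theta_\fm\mapsto\tr I(\fm)(\phi)\qquad\text{and, for $\GL_{N-1}$,}\qquad\Theta_\fm\mapsto\Theta_{\fm\cup\{\chi\}}(\tau)
\]
satisfy both conditions. Since a generic irreducible representation equals its standard module, the lemma follows.
\end{proof}

\subsection{Test functions}

For $t\ge2$ and $1/t\le r\le1$, let $\cH(t,r)$ be the set of even $\rO(N)$-invariant functions $h$ on $\fp_\C$ that are Fourier transforms of smooth functions supported in $|Y|\le r$, and that satisfy
\[
|h(\xi)|\le C_k(1+|\xi|/t)^{-k}\qquad(k\ge0,\ |\operatorname{Im}\xi|\le N^2)
\]
for fixed constants $C_k$. Let $f_h$ be the bi-$\rO(N)$-invariant function on $G(\R)/\R_{>0}$ with spherical transform $h$. Let $k_M(x,y)$ be the invariant kernel on $X_M$ with the same transform. By the spherical Paley--Wiener theorem and the inversion formula,
\begin{equation}\label{eq:kM}
k_M(x,y)=0\ \text{ if }\dist(x,y)>r,\qquad k_M\ll t^{\dim X_M}.
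\end{equation}

Fix a finite set $S$ of primes containing those where $\omega$ ramifies. A bi-$\bK^S$-invariant function has \emph{size $D$}, for an integer $D\ge2$, if it is bounded by $D$ and is supported on matrices $B$ with $DB$ and $DB^{-1}$ integral. Our test functions on $\tG(\A_f)$ are $\tau=\tau_S\otimes\tau^S$, where $\tau_S$ is fixed, $\tau^S$ has size $D$, and
\begin{equation}\label{eq:central}
\tau(zB)=\omega(z)\tau(B)\qquad(z\in\widehat\Z^\times).
\end{equation}
Condition \eqref{eq:central} selects the central character $\omega$. It can be imposed by averaging, which does not change the twisted traces on $\cF$. Implied constants may depend on $\tau_S$ and on the $C_k$.

Let $K_0$ be a fixed principal congruence subgroup containing $\bK^S$ under which $\tau$ is bi-invariant. After multiplying $D$ by a constant, we may assume that $N!$ divides $D$ and that the support condition also holds at $S$. For $\pi\in\cF$, we have $\tr\tpi_f(\tau)\ll D^A$, and this trace vanishes unless $\pi_f^{K_0}\ne0$.

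\subsection{Some lemmas on displacement}

A Siegel set for $\Gamma_M$ consists of points $x=uao$. Here $u$ lies in a compact set of upper unipotent matrices in $M(\R)$, $a=\diag(y_1,\dots,y_N)$, $\prod y_i=1$, and $y_i\gg y_{i+1}$ within each block of $M$. On it, $1+\hgt(x)\asymp1+\max|\log y_i|$. The measure is $\delta(a)^{-1}du\,da$, where $\delta(a)=\prod y_i/y_j$ over the pairs $i<j$ in a common block.

\begin{lemma}\label{lem:count}
\begin{enumerate}[(1)]
\item If $x$ lies in the Siegel set and $\disp_\gamma(x)\le1$ for some $\gamma\in\cG_M(D)$, then $D^{-A}\ll y_iy_{i'}\ll D^A$ for all $i$.
\item For $L\ge1$,
\[
\int_{\Gamma_M\bs X_M,\ \hgt\le L}\#\{\gamma\in\cG_M(D)\mid\disp_\gamma(x)\le1\}\,dx\ll D^AL^N.
\]
\item For a main class $\cC$ and $L\ge0$,
\[
\int_{\Gamma\bs X,\ \hgt\ge L}\#\{\gamma\in\cC\cap\cG_G(D)\mid\disp_\gamma(x)\le1\}\,dx\ll D^Ae^{-cL}.
\]
\end{enumerate}
\end{lemma}

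\begin{proof}
Since $a^{-1}ua$ is bounded and $|\det B|\le D^N$, the inequality $\disp_\gamma(x)\le1$ gives $B_{ij}\ll Dy_iy_j$. The entry $B_{ij'}$ vanishes unless $i$ and $j$ lie in the same block. As $B$ is invertible, for each $i$ there are $k\ge i\ge j$ in the block of $i$ with $B_{kj'}\ne0$. Thus $y_iy_{i'}\gg y_ky_{j'}\gg D^{-2}$, and (1) follows from $\prod y_i=1$. The number of possible $B$ is therefore
\begin{equation}\label{eq:box}
\ll D^A\prod_{i,j\text{ in a common block}}(1+y_iy_{j'})\ll D^A\delta(a).
\end{equation}
This proves (2).

For $B\in\cA$ we have $B_{11}=0$, which saves the factor $1+y_1^2$ in \eqref{eq:box}. For $B\in\cS\cup\cR$, the entries $B_{11},B_{12},B_{22}$ leave at most two values for $B_{21}$, which saves $1+y_1y_2$. In the latter case $N\ge3$, so $y_2\gg D^{-A}$ by (1). Since $y_1\gg e^{c\hgt(x)}$, we obtain (3).
\end{proof}

\begin{lemma}\label{lem:jordan}
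There is $A_0$ with the following property. Suppose that $\gamma=\sigma e^U\in\cG_M(D)$, $x\in X_M$, and $\disp_\gamma(x)\le r\le D^{-A_0}$. Then the fixed-point set $X_M^\sigma$ is nonempty, every eigenvalue $\zeta\ne1$ of $\Ad(\sigma)$ satisfies $|\zeta-1|\gg D^{-A}$, and
\[
|U|_x+\dist(x,X_M^\sigma)\ll D^Ar.
\]
\end{lemma}

\begin{proof}
The matrix $C=x^{-1}BB^{-T}x$ has determinant $1$ and singular values $1+O(r)$. Let $z,z'$ be eigenvalues of $C$. Since $D^2BB^{-T}$ is integral, $D^4(z\bar z-1)$ and $D^2(z-z')$ are algebraic integers of degree at most $N^2$, and their conjugates are $O(D^4)$. Each is therefore zero or of absolute value $\gg D^{-A}$. For large $A_0$, it follows that $|z|=1$ and that distinct eigenvalues are $\gg D^{-A}$ apart. So $\sigma$ generates a relatively compact group and has a fixed point. The assertion on $\zeta$ follows because $\zeta^2$ has the form $z/z'$.

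We have $|C|^2=N+O(r^2)$. Schur triangularization thus gives $C=k+O(r)$, where $k$ is unitary with the same eigenvalues as $C$. By Hermite interpolation, $C_s=F(C)$ for a polynomial $F$ of bounded degree that fixes these eigenvalues and has coefficients $O(D^A)$. Hence $C_s=F(k)+O(D^Ar)=C+O(D^Ar)$. As $CC_s^{-1}=x^{-1}e^{2U}x$, we get $|U|_x\ll D^Ar$, and then $\disp_\sigma(x)\ll D^Ar$.

Finally, write $x=\exp_y(Z)$ with $y\in X_M^\sigma$ and $Z$ normal to $X_M^\sigma$. Since the curvature is nonpositive, $\disp_\sigma(x)\ge|Z-\sigma Z|\gg D^{-A}|Z|$.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $\sigma\in\tM(\Q)$ be semisimple with $X_M^\sigma\neq\emptyset$. Then $\dim X_M^\sigma\le d-1$ unless $M=G$ and $\sigma$ lies in a main class. In that event $\dim X^\sigma\le d$, except that $\dim X^\sigma=n^2+n$ for $\sigma\in\cA$ in case {\rm(III)}.
\end{lemma}

\begin{proof}
Let $M=G$. After conjugation in $G(\R)$, the matrix $B$ of $\sigma$ is orthogonal, and $\fp^\sigma$ consists of the symmetric matrices anticommuting with $B$. Let $a,b,k_2$ be the multiplicities of the eigenvalues $1,-1,i$ of $B$, and let $k_3$ be the number of remaining conjugate pairs. Then
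\[
\dim\fp^\sigma\le ab+k_2(k_2+1)+k_3^2/2,
\]
with equality if $k_3=0$. Put $k_1=\lfloor(a+b)/2\rfloor$, so that $k_1+k_2+k_3=n$. For odd $N$ we have $ab\le k_1(k_1+1)$, and the bound is less than $n^2+n$ unless $k_1=n$ or $k_2=n$. For even $N$ we have $ab\le k_1^2$, and the bound is less than $n^2$ unless $k_1=n$ or $k_2=n$. Now $k_1=n$ means $\sigma\in\cS$, while $k_2=n$ means $\sigma\in\cA$ or $\sigma\in\cR$ according as $N$ is even or odd.

If $M\ne G$ has blocks $(n_1,\dots,n_l,N-2k,n_l,\dots,n_1)$, then $\sigma$ interchanges the paired factors. Hence $\dim X_M^\sigma\le k(k+1)/2+(n-k)(n-k+1)$. This is convex in $k$, and is at most $d-1$ for $k=1$ and $k=n$.
\end{proof}

\section{On the geometric side for small times}\label{sec:geom}

\subsection{Statement of the theorem}

View $f_h$ as a function of $B$, and let $f$ be the restriction of $f_h\otimes\tau$ to $\tG(\A)^1$. Let $J(h,\tau)$ be the value at $T=0$ of the polynomial $J^T(f)$ of the twisted trace formula \cite{LW13}. It is unchanged by $\bK$-conjugation of $f$, so in this section we may assume $\tau(kBk^T)=\tau(B)$ for $k\in\bK$.

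\begin{theorem}\label{thm:geom}
\begin{enumerate}[(1)]
\item There is a linear form $\Lambda_{\rm geom}$, with $\Lambda_{\rm geom}(\tau)\ll D^A$, such that for $h\in\cH(t,r)$ and $r\le t^{-1/2}$,
\[
J(h,\tau)=\Lambda_{\rm geom}(\tau)V(h)+O\bigl(D^A(tr\log t)^At^{d-1}\bigr).
\]
\item There is $A_1$ with the following property. Let $b$ range over a bounded set of smooth functions supported in $[1/2,2]$, let $1/t\le r\le D^{-A_1}$, and put
\begin{equation}\label{eq:wave}
h(\xi)=\int b(s)e^{\pm itrs}\cos(rs\,\nu(\xi))\,ds\in\cH(t,2r).
\end{equation}
Then $J(h,\tau)\ll_k1+D^{A_k}t^A(tr)^{-k}$ for every $k$.
\end{enumerate}
\end{theorem}

\subsection{Smoothing the truncation}

Put $L=C\log(tD)$, where $C$ is a sufficiently large constant.

\begin{proposition}\label{prop:smooth}
We have
\begin{equation}\label{eq:smooth}
J(h,\tau)=\sum_P\int_{\Gamma_M\bs X_M}W_P(x)\sum_{\gamma\in\cG_M(D)}\tau_P(\gamma)\,k_M(x,\gamma x)\,dx+O(1),
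\end{equation}
where $P$ runs over the $\theta$-stable standard parabolic subgroups. The functions $W_P$ and $\tau_P$ are $\Gamma_M$-invariant and have the following properties.
\begin{enumerate}[(a)]
\item $\tau_G=\tau$ and $\tau_P\ll D^A$.
\item $W_P$ is smooth. It and each of its covariant derivatives are bounded independently of $t$ and $D$.
\item $W_G(x)=1$ if $\hgt(x)\le cL$.
\item If $W_P(x)\ne0$ and $\disp_\gamma(x)\le1$ for some $\gamma\in\cG_M(D)$, then $\hgt(x)\ll L$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the notation of \cite[\S2]{Wak26}. By \cite[Theorem 4.1]{Wak26}, $J^T(f)$ is a polynomial in $T\in\fa_{M_0}^G$ of degree less than $N$. Moreover, once $d(T)=\min_\alpha\alpha(T)$ exceeds a constant,
\begin{equation}\label{eq:wak}
J^T(f)=\sum_P(-1)^{\dim\fa_{\widetilde P}^{\tG}}\int_{P(\Q)\bs G(\A)^1}W_P^T(x)K_{\widetilde P}(x,x)\,dx+O\bigl((1+\|T\|)^Ae^{-d(T)}\|f\|\bigr).
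\end{equation}
Here $\|f\|$ is an $L^1$ Sobolev norm of fixed order, the implied constant depends only on $K_0$, and
\begin{gather*}
K_{\widetilde P}(x,x)=\sum_{\gamma\in\tM(\Q)}\int_{N_P(\A)}f(x^{-1}\gamma ux)\,du,\\
W_P^T(x)=\sum_{Q^+=R^-=P}\ \sum_{\xi\in Q(\Q)\bs P(\Q)}F^Q(\xi x,T)\,\widetilde\sigma_Q^R(H_0(\xi x)-T).
\end{gather*}
The groups $Q\subset R$ are standard, $Q^+$ is the smallest $\theta$-stable parabolic subgroup containing $Q$, and $R^-$ is the largest one contained in $R$. In our situation $\|f\|\ll(tD)^A$.

Apply the Iwasawa decomposition and $M(\A_f)=M(\Q)M(\widehat\Z)$. The integral in \eqref{eq:wak} becomes the one in \eqref{eq:smooth}, with $W_P^T$ in place of $W_P$. Indeed, the normalized constant term of $f_h$ gives $k_M$, and $\tau_P$ is a constant multiple of the normalized constant term of $\tau$. This proves (a).

Let $\varphi^Q$ be the characteristic function of $\{H\mid\varpi(H)\le0,\ \varpi\in\widehat\Delta_{P_0}^Q\}$, and let $x$ lie in an open Siegel set for $M$. Then $F^Q(x,T)=\varphi^Q(H_0(x)-T)$ for $Q\subset P$. Langlands' combinatorial lemma gives $\sum_{Q\subset P}\varphi^Q\tau_Q^P=1$. So the terms with $\xi=1$ already exhaust Arthur's partition formula \cite[\S2.6]{Wak26}, and all other terms vanish. As $\widetilde\sigma_Q^R\le\tau_Q^P$, we obtain
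\[
W_P^T(x)=\Phi_P(H_0(x)-T),\qquad\Phi_P=\sum_{Q^+=R^-=P}\varphi^Q\,\widetilde\sigma_Q^R.
\]
Choose $\psi\in C_c^\infty(\fa_{M_0}^G)$ with integral $1$ and with vanishing moments of orders $1,\dots,N-1$. Define $T_L$ by $\alpha(T_L)=L$ for all simple roots $\alpha$. Then
\[
J^0(f)=\sum_{j=1}^N(-1)^{j-1}\binom Nj\int J^{jT_L+T'}(f)\psi(T')\,dT'.
\]
Let $W_P$ be the same average of the $W_P^T$. This gives \eqref{eq:smooth}. Convolution with $\psi$ makes $\Phi_P$ smooth, and $H_0$ has bounded covariant derivatives of every positive order, so (b) holds. Since $\Phi_G=1$ wherever $\varphi^G=1$, we get (c).

In (d), Lemma~\ref{lem:count}(1) gives $H_0(x)-\theta H_0(x)\ll\log D$. Suppose that $H_0(x)/L$ were unbounded. Normalizing and passing to a limit, we would find $Q,R$ and a $\theta$-invariant $H\ne0$ in the closure of the support of $\varphi^Q\widetilde\sigma_Q^R$, with $\alpha(H)\ge0$ on $\Delta_{P_0}^P$. The conditions for $Q$ force $\alpha(H)=0$ on $\Delta_{P_0}^Q$, and hence on $\Delta_{P_0}^P$, since $Q^+=P$. If $\alpha$ is any other simple root, one of $\alpha,\theta\alpha$ is not a root of $M_R$, and so $\alpha(H)\le0$. Thus $H\in\fa_{\widetilde P}$ is antidominant. The last condition defining $\widetilde\sigma_Q^R$ says that the fundamental weights of $\widetilde P$ are nonnegative on $H$. Therefore $H=0$, a contradiction.
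\end{proof}

\subsection{Proof of Theorem \ref{thm:geom} (1)}

If $r\ge D^{-A}$, then $t\le D^{2A}$, and the assertion follows from \eqref{eq:kM}, \eqref{eq:smooth} and Lemma~\ref{lem:count}(2), together with the bound for $\Lambda_{\rm geom}$ below. We may thus assume that $r$ is smaller than any fixed power of $D^{-1}$ that we need.

\smallskip\noindent\emph{Step 1: the elements outside the main classes.}
By Lemma~\ref{lem:jordan}, only elements with $X_M^\sigma\ne\emptyset$ contribute. Let $\mathcal E\subset\cG_M(D)$ be a $\Gamma_M$-stable set on which $\dim X_M^\sigma=e$. We claim that, with $\varrho=D^Ar$ and any $L'\ge1$,
\begin{equation}\label{eq:tube}
\int_{\hgt\le L'}\#\{\gamma\in\mathcal E\mid\disp_\gamma(x)\le r\}\,dx\ll\varrho^{\dim X_M-e}\int_{\hgt\le L'+1}n_{\mathcal E}(x)\,dx,
\end{equation}
where $n_{\mathcal E}(x)=\#\{\gamma\in\mathcal E\mid\disp_\sigma(x)\le1/4,\ |U|_x\le\varrho\}$.

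To see this, unfold both sides into sums of volumes in $\Gamma_{M,\gamma}\bs X_M$. Consider the $\Gamma_{M,\gamma}$-stable set of $y\in X_M^\sigma$ with $\hgt(y)\le L'+1/2$ and $|U|_y\le c\varrho$. By Lemma~\ref{lem:jordan}, the set occurring on the left lies in the normal tube of radius $\varrho$ over it. The set occurring on the right contains the normal tube of radius $1/8$. The normal exponential map has Jacobian $\asymp1$ in this range, and \eqref{eq:tube} follows.

Take $L'\asymp L$, and suppose that the last integral in \eqref{eq:tube} is $O(D^AL^N\varrho^g)$. By \eqref{eq:kM}, the set $\mathcal E$ then contributes $O(D^A(tr\log t)^At^{e-g})$ to \eqref{eq:smooth}. So we need $e-g\le d-1$. By Lemma~\ref{lem:dim}, the elements to be removed fall into three sets.

(i) $e\le d-1$. This includes all terms with $M\ne G$. The elements counted by $n_{\mathcal E}(x)$ have $\disp_\gamma(x)\le1$, so Lemma~\ref{lem:count}(2) gives $g=0$.

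(ii) $M=G$, $e=d$, and $U\ne0$. The eigenvalues of $BB^{-T}$ are $\pm1$, so $(BB^{-T})^2=e^{4U}$. Hence $U$ lies in a fixed lattice $D^{-A}M_N(\Z)$, and $\sigma\in\cG_G(D^A)$. Group the elements counted by $n_{\mathcal E}(x)$ according to $\sigma$ and the primitive lattice vector $U_0$ on the ray of $U$. A group has at most $\varrho/|U_0|_x$ members. On the other hand, the elements $\sigma e^{kU_0}$ with $1\le k\le c/|U_0|_x$ lie in $\cG_G(D^A)$ and displace $x$ by at most $1$. They are all distinct, also for different groups. Lemma~\ref{lem:count}(2) now gives $g=1$.

(iii) Case (III), $\sigma=E\in\cA$, and $\operatorname{rank}U\ge2$. The element $\gamma$ is determined by the alternating matrix $E$ and the symmetric matrix $UE$. As in (ii), their denominators divide $D^A$. On the Siegel set, $E_{ij}\ll D^Ay_iy_j$ and $(UE)_{ij}\ll\varrho D^Ay_iy_j$. Comparison with \eqref{eq:box} gives
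\[
n_{\mathcal E}(x)\ll D^A\delta(a)\prod_{i\le j}r_{ij},\qquad r_{ij}=\frac{1+\varrho y_iy_j}{1+y_iy_j}\le\min\Bigl(1,\ \varrho+\frac1{y_iy_j}\Bigr).
\]
If $n_{\mathcal E}(x)\ne0$, then $UE$ has a nonzero entry outside the position $(1,1)$, so $\varrho y_1y_2\gg D^{-A}$. Thus $r_{11},r_{12}\ll D^A\varrho$. For $3\le j\le N-1$, Lemma~\ref{lem:count}(1) gives $(y_1y_j)(y_2y_{j'})\gg D^{-A}/\varrho$, whence $r_{1j}r_{2j'}\ll D^A\varrho$. No pair of indices has been used twice. So $g=N-1$, and $e-g=n^2-n+1\le d-1$.

By Lemma~\ref{lem:count}(3) and Proposition~\ref{prop:smooth}(c), we may replace $W_G$ by $1$ in the remaining terms, at a cost $O(1)$. Up to the stated error, $J(h,\tau)$ is therefore the sum over the main classes of
\begin{equation}\label{eq:main}
\int_{\Gamma\bs X}\sum_{\gamma\in\cC(\Q)}\tau(\gamma)k_G(x,\gamma x)\,dx=\sum_{\mathcal O\subset\cC(\R)}a_{\mathcal O}(\tau)\,\mathrm{Orb}_{\mathcal O}(f_h).
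\end{equation}
Here $\mathcal O$ runs over the finitely many real orbits and $\mathrm{Orb}_{\mathcal O}$ is the orbital integral. Apply the same unfolding to $|\tau|$ and to the characteristic function of $\dist\le1$. Lemma~\ref{lem:count}(3) then gives absolute convergence and $a_{\mathcal O}(\tau)\ll D^A$.

\smallskip\noindent\emph{Step 2: the real orbital integrals.}
Put $F_0(Y)=(2\pi)^{-\dim X}\int_\fp h(\xi)e^{i\tr\xi Y}d\xi$. This function is supported in $|Y|\le r$, and $\nabla F_0\ll t^{\dim X+1}$. The Plancherel density of $X$ is proportional to $\prod_{i<j}(\lambda_i-\lambda_j)\tanh\frac\pi2(\lambda_i-\lambda_j)$. Harish-Chandra's integral shows that the spherical function at $e^Y$ is $\int_{\rO(N)}e^{i\tr(\lambda kYk^{-1})}dk+O(|Y|+|\lambda||Y|^2)$. Inserting both facts into the inversion formula, we get
\begin{equation}\label{eq:flat}
f_h(e^{Y+O(r^2)})=F_0(Y)+O\bigl((tr)^2t^{\dim X-1}\bigr)\qquad(|Y|\ll r).
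\end{equation}

Let $\mathcal O$ be semisimple, with a representative $\sigma\in\rO(N)$. Write $\fp=\fp^\sigma\oplus\fq$ and $e=\dim\fp^\sigma$. The orbital integral is the integral of $f_h(e^{-Z}e^{\sigma Z})$ over $Z\in\fq$, against a Jacobian $1+O(|Z|)$. Only $|Z|\ll r$ matters. By \eqref{eq:flat}, it equals
\begin{equation}\label{eq:orb}
\frac{(2\pi)^{-e}}{|\det(1-\sigma\mid\fq)|}\int_{\fp^\sigma}h(\xi)\,d\xi+O\bigl((tr)^At^{e-1}\bigr).
\end{equation}
If $e<d$, this is part of the error. If $e=d$, Weyl's integration formula on $\fp^\sigma$ shows that the main term is a positive multiple of $V(h)$. The only orbit with $e>d$ is $\cA(\R)$ in case (III). Its coefficient is a multiple of the integral of $\tau$ over $\cA(\A_f)$, for a measure invariant under scalars. This vanishes by \eqref{eq:central}.

There remain the two orbits of $\cR(\R)$ in case (III). Let $\sigma=E_0$ be orthogonal and alternating, and put $U=\pm vv^TE_0^{-1}$. Up to a constant, the orbital integral is the integral of $f_h(e^{-Z}e^Ue^{-Z})$ over $(Z,v)\in\fq\times\R^N$, against the same Jacobian. On the support we have $|Z|,|v|^2\ll r$, by the triangularization argument of Lemma~\ref{lem:jordan}. The symmetric part $U_\fp$ of $U$ lies in $\fp^\sigma$. By \eqref{eq:flat}, the integral is
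\[
\int_{\R^N}\int_\fq F_0(U_\fp-2Z)\,dZ\,dv+O\bigl((tr)^At^{n^2-1}\bigr).
\]
The inner integral is a constant multiple of $\int_{\fp^\sigma}h(\xi)\exp(\pm i\,v^TE_0^{-1}\xi v)\,d\xi$. If $\xi\in\fp^\sigma$ has eigenvalues $\pm\mu_j$, so does the symmetric matrix $E_0^{-1}\xi$. After we insert $e^{-\eta|v|^2}$, the integral over $v$ is $\pi^n\prod_j(\eta^2+\mu_j^2)^{-1/2}$. As $\eta\to0$, this cancels the factor $\prod|\mu_j|$ in the Weyl density of $\fp^\sigma$. By dominated convergence we again obtain a multiple of $V(h)$. \qed

\subsection{Proof of Theorem \ref{thm:geom} (2)}

Insert $1=\int_{X_M}\chi(\dist(x,z))\,dz$ into \eqref{eq:smooth}, where $\chi$ is even, smooth and supported in $[-1/10,1/10]$. By Proposition~\ref{prop:smooth}(d) and Lemma~\ref{lem:count}(2), it is enough to prove
\begin{equation}\label{eq:local}
\int_{X_M}\chi(\dist(x,z))W_P(x)k_M(x,\gamma x)\,dx\ll D^{A_k}t^A(tr)^{-k}
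\end{equation}
uniformly in $z\in X_M$ and $\gamma\in\cG_M(D)$. We may assume that $\disp_\gamma\le2r$ at some point of the support, so that Lemma~\ref{lem:jordan} applies.

Conjugate by $M(\R)$ so that $o$ is the point of $X_M^\sigma$ nearest to $z$. Then $|U|\ll D^Ar$. Write $T_oX_M=\fp_M^\sigma\oplus\fq$, and use the coordinates $x=e^Ye^{rZ}o$ with $Y\in\fp_M^\sigma$ and $Z\in\fq$. Put
\[
q(Y,Z)=r^{-2}\disp_\gamma(x)^2,\qquad U_Y=r^{-1}e^{-Y}Ue^Y.
\]
On the part of the support of $\chi$ where $q\le8$, we have $|Y|\le1$ and $|Z|,|U_Y|\ll D^A$. Since $x^{-1}\gamma x=e^{-rZ}e^{rU_Y}e^{r\sigma Z}\sigma$, Taylor's formula gives
\[
q=q_0+O(D^Ar),\qquad q_0=|\sigma Z-Z|^2+\tfrac12|U_Y|^2,
\]
and the same estimate holds for each derivative. Here we used that the symmetric part of $U_Y$ lies in $\fp_M^\sigma$, and that its squared norm is $|U_Y|^2/2$ because $\tr U_Y^2=0$.

We claim that
\begin{equation}\label{eq:grad}
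|\nabla q|\gg D^{-A}\qquad\text{where }1/8\le q\le8.
\end{equation}
First, $Z\cdot\nabla_Zq_0=2|\sigma Z-Z|^2$. Second, for $Y'\in\fp_M^\sigma$, the derivative of $\frac12|e^{-sY'}U_Ye^{sY'}|^2$ at $s=0$ is $-\tr(Y'[U_Y,U_Y^T])$, and $[U_Y,U_Y^T]$ belongs to $\fp_M^\sigma$. A normal nilpotent matrix is zero, so compactness gives $|[U_Y,U_Y^T]|\gg|U_Y|^2$. Hence $|\nabla_Yq_0|\gg|U_Y|^2$. These two facts give $|\nabla q_0|\gg D^{-A}q_0$, and \eqref{eq:grad} follows if $A_1$ is large.

Put $m=\dim X_M$ and $\chi_+^a(s)=s_+^a/\Gamma(a+1)$. By Hadamard's construction \cite[\S17.4]{Hor85}, for $0<s\le1$ the kernel of $\cos(s\sqrt{\Delta-|\rho_M|^2})$ on $X_M$ is a finite sum
\[
\sum_{j\ge0}u_j(x,y)\,s\,\chi_+^{j-(m+1)/2}\bigl(s^2-\dist(x,y)^2\bigr)
\]
plus a remainder of class $C^k$. The $u_j$ are smooth, and all terms are $M(\R)$-invariant. By \eqref{eq:wave} and integration by parts, the remainder contributes $O((tr)^{-k})$ to \eqref{eq:local}. The $j$th term contributes
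\begin{equation}\label{eq:had}
r^{\dim\fq+2j-m}\int b(s)\,s\,e^{\pm itrs}\bigl(\chi_+^{j-(m+1)/2}*m_j\bigr)(s^2)\,ds.
\end{equation}
Here $m_j$ is the push-forward under $q$ of a density in $(Y,Z)$. This density is the product of $\chi W_Pu_j(x,\gamma x)$, the Jacobian divided by $r^{\dim\fq}$, and a smooth cutoff in $q$ that equals $1$ for $q\le5$ and $0$ for $q\ge8$. Its derivatives and those of $q$, up to any fixed order, are bounded by a power of $D$.

The measure $m_j$ has total variation $O(D^A)$. By \eqref{eq:grad}, it has a smooth density on $(1/8,\infty)$, whose derivatives of order $k$ are $O(D^{A_k})$. So the convolution in \eqref{eq:had} is smooth on $[1/4,4]$, with bounds of the same kind. We integrate by parts $k$ times and use $r^{-m}\le t^m$. This proves \eqref{eq:local}. \qed

\section{On the Weyl law with Hecke operators}\label{sec:weyl}

\subsection{Statement of the theorem}

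\begin{theorem}\label{thm:weyl}
Fix $\phi_S\in C_c^\infty(G(\Q_S))$, and let $\phi=\phi_S\otimes\phi^S$, where $\phi^S$ has size $D$. There is a number $c(\phi)$ such that the following hold for $t\ge2$.
\begin{enumerate}[(1)]
\item For every $\varepsilon>0$,
\[
\sum_{\pi\in\cF(t)}\tr\pi_f(\phi)=c(\phi)\,t^d+O_{\phi_S,\varepsilon}\bigl(D^{A_\varepsilon}t^{d-1+\varepsilon}\bigr).
\]
\item Let $\Omega\subset\R^n$ be a bounded open set with Lipschitz boundary, stable under signed permutations. For some $\eta_0>0$ depending only on $N$,
\[
\sum_{\pi\in\cF,\ \mu_\pi\in t\Omega}\tr\pi_f(\phi)=c(\phi)\,t^d\int_\Omega\beta(\mu)\,d\mu+O_{\phi_S,\Omega}\bigl(D^At^{d-\eta_0}\bigr).
\]
\end{enumerate}
\end{theorem}

Put
\[
I(h,\tau)=\sum_{\pi\in\cF}h(\lambda_\pi)\tr\tpi_f(\tau).
\]
We prove the theorem by induction on $N$, together with the following two estimates. There is a linear form $\Lambda$, with $\Lambda(\tau)\ll D^A$, such that
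\begin{equation}\label{eq:short}
I(h,\tau)=\Lambda(\tau)V(h)+O\bigl(D^A(tr\log t)^At^{d-1}\bigr)\qquad(h\in\cH(t,r),\ r\le t^{-1/2}).
\end{equation}
Also, if $\eta>0$ and $h$ is given by \eqref{eq:wave}, then, after enlarging $A_1$,
\begin{equation}\label{eq:long}
I(h,\tau)\ll D^{A_\eta}t^{d-1}(\log t)^N\qquad(t^{\eta-1}\ll r\le D^{-A_1}).
\end{equation}

\subsection{The spectral side}

In case (II), let $I'$ and $\Lambda'$ be the forms $I$ and $\Lambda$ for $\GL_{2n}$ with trivial central character. Let $h'$ be the restriction of $h$ to $2n\times2n$ matrices. Let $\tau'$ be the test function attached to $\tau$ and $\chi=\omega$ by Lemma~\ref{lem:pw}(2) at $S$, and by the Satake isomorphism outside $S$. The latter part has size $D^A$.

\begin{proposition}\label{prop:spec}
For $h\in\cH(t,1)$, up to an error $O(D^At^{d-1}(\log t)^N)$, the value $J(h,\tau)$ equals $I(h,\tau)$ in cases {\rm(I)} and {\rm(III)}, and $I(h,\tau)+\frac12I'(h',\tau')$ in case {\rm(II)}.
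\end{proposition}

\begin{proof}
We recall the spectral expansion \cite[\S14.3]{LW13}, \cite{MW26}. It is a finite sum over conjugacy classes of Levi subgroups $M$, now not necessarily $\theta$-stable, and over twisted Weyl elements $\tilde s$ preserving $M$. Each term is a constant multiple of
\begin{equation}\label{eq:spec}
\sum_\Pi\int_{(\fa_M^*)^{\tilde s}}\tr\bigl(\mathcal M(\Pi,\lambda)\,\mathcal U(\Pi,\lambda,f)\bigr)\,d\lambda.
\end{equation}
Here $\Pi$ runs over the discrete automorphic representations of $M$ with $\tilde s\Pi\cong\Pi$. The operator $\mathcal U$ is the twisted action of $f$ on the induced representation, followed by a unitary intertwining operator. If $\tilde s$ has no nonzero fixed vector, then $\mathcal M=1$ and the constant is $|W(M)|^{-1}|\det(\tilde s-1\mid\fa_M^G)|^{-1}$. In general, put $l=\dim\fa_M^{\tilde s}$. The combinatorial formula of \cite{MW26} writes $\mathcal M$ as a finite linear combination of products of unitary operators and $l$ first derivatives of rank-one intertwining operators. The variables of these $l$ derivatives are coordinates on $(\fa_M^*)^{\tilde s}$.

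Only the $\rO(N)K_0$-fixed vectors matter. They form a space of bounded dimension, on which $\|\mathcal U\|\ll D^A|h(\lambda_\Pi+\lambda)|$. On this space, a rank-one operator $M(s)$ satisfies
\[
\int_{-y}^y\|M'(is)\|\,ds\ll y\log(y+|\lambda_\Pi|)\qquad(y\ge2).
\]
This follows from the estimates for Rankin--Selberg normalizing factors \cite{LM09,FL17} and for normalized local operators \cite{MS04}; see \cite[\S5]{FM21}. Suppose that the number of contributing $\Pi$ with $|\lambda_\Pi|\le y$ is $O(y^{e-l})$. A dyadic decomposition then bounds \eqref{eq:spec} by $D^At^e(\log t)^N$.

The element $\tilde s$ permutes the blocks of $M$ and takes contragredients. On each cycle, $\Pi$ is determined by one component.
\begin{itemize}
\item A cycle of even length with blocks $\GL_k$ adds $1$ to $l$. By the Weyl bound for the discrete spectrum \cite{Mul07}, it adds $k(k+1)/2$ to $e$.
\item On a cycle of odd length the component is self-dual. By \cite{MW89}, it is built from a self-dual spherical cuspidal representation of some $\GL_m$, of bounded level. If $m<N$, the induction hypothesis shows that this cycle adds $k(k+1)$ to $e$, where $k=\lfloor m/2\rfloor$.
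\end{itemize}
The sum of the integers $k$ is at most $n$. An even cycle with $k=n$ gives $e=n(n+1)/2\le d-1$.

Suppose that every $k$ is less than $n$. Then $e=0$ if $n=1$, and $e\le n^2-n+2$ otherwise. This gives $e\le d-1$, with one exception: case (III) with $n=2$ and two self-dual cuspidal components on $\GL_2$. Their central characters have product $\omega\ne1$ by \eqref{eq:central}. So one component is dihedral, and we may take $e=3=d-1$.

There remain the odd cycles with $k=n$. If $m=N$, multiplicity one shows that we obtain $I(h,\tau)$. Otherwise $N$ is odd, $M=\GL_{2n}\times\GL_1$, and $\Pi=\pi\otimes\chi$ with $\pi$ self-dual cuspidal and $\omega_\pi\chi=\omega$. The constant is then $1/2$. By induction, the terms with $\omega_\pi\ne1$ contribute $O(D^At^{n^2})$, which is admissible.

For the terms with $\omega_\pi=1$, use the Eisenstein series at $0$ to realize $\pi\times\omega$ in automorphic forms. By the functional equation, the twisted operator in \eqref{eq:spec} becomes $\varphi\mapsto\varphi\circ\theta$. The Whittaker coefficient of this realization is nonzero, because $L(s,\pi\otimes\omega)$ has no pole at $s=1$. Hence the operator has the Whittaker normalization, and these terms add up to $\frac12I'(h',\tau')$.
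\end{proof}

In case (II) we have $V(h')=V(h)$. So Theorem~\ref{thm:geom}, Proposition~\ref{prop:spec} and the induction hypothesis give \eqref{eq:short} and \eqref{eq:long}, with
\begin{equation}\label{eq:Lambda}
\Lambda=\Lambda_{\rm geom}\ \text{ in cases (I), (III)},\qquad\Lambda=\Lambda_{\rm geom}-\Lambda_{\rm Eis}\ \text{ in case (II)},
\end{equation}
where $\Lambda_{\rm Eis}(\tau)=\frac12\Lambda'(\tau')$.

\subsection{Proof of Theorem \ref{thm:weyl} (1)}

By Lemma~\ref{lem:pw}(1), it suffices to prove
\begin{equation}\label{eq:twisted}
\sum_{\pi\in\cF(t)}\tr\tpi_f(\tau)=\Lambda(\tau)t^d+O\bigl(D^{A_\varepsilon}t^{d-1+\varepsilon}\bigr).
\end{equation}
Put $r_1=D^{-A_1}/2$ and $r_0=t^{\eta-1}$, with $\eta$ small in terms of $\varepsilon$. We may assume $r_0\le r_1$, since otherwise $t\ll D^A$ and \eqref{eq:twisted} follows from the ordinary Weyl bound.

Choose even functions $\psi_0,\psi_1\in C_c^\infty(-1,1)$ such that $\psi_0=1$ near $0$, $\psi_1(0)=1$, $\widehat\psi_1\ge0$, and $\widehat\psi_1(0)>0$. Consider the function of $\nu=\nu(\xi)$ given by
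\[
h_t=\frac2\pi\int_0^\infty\psi_1(s/r_1)\sin(ts)\cos(s\nu)\,\frac{ds}s=(1_{[-t,t]}*g_1)(\nu),\qquad g_1(y)=\frac{r_1}{2\pi}\widehat\psi_1(r_1y).
\]
Split the integral by means of $\psi_0(s/r_0)$. The outer part is a sum of $O(\log t)$ functions of the form \eqref{eq:wave}, to which \eqref{eq:long} applies. The inner part lies in $\cH(t,r_0)$ and has the form $1_{[-t,t]}*g_0$. Here $g_0(y)\ll_kr_0(1+r_0|y|)^{-k}$, and $g_0$ has the same moments as $g_1$. Its image under $V$ is therefore
\[
\int g_0(y)(t+y)^d\,dy+O(1)=t^d+O(D^At^{d-1}).
\]
Applying \eqref{eq:short}, we find
\begin{equation}\label{eq:smoothed}
I(h_t,\tau)=\Lambda(\tau)t^d+O\bigl(D^{A_\varepsilon}t^{d-1+\varepsilon}\bigr).
\end{equation}

By Lemma~\ref{lem:pw}(1), there is a fixed $\tau^+$ with $\tr\tpi_f(\tau^+)=\dim\pi_f^{K_0}$ on $\cF$. Only finitely many $\pi$ of level $K_0$ have $\nu_\pi\notin\R$, and these are harmless. For $\tau^+$ the number $r_1$ is a constant. The difference $h_{t+1}-h_t$ is then nonnegative on $\R$, and is $\gg1$ on $[t,t+1]$. Thus \eqref{eq:smoothed} gives
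\[
\#\{\pi\in\cF\mid\pi_f^{K_0}\ne0,\ t\le\nu_\pi\le t+1\}\ll t^{d-1+\varepsilon}.
\]
For general $\tau$ and $\nu\ge0$, we have $h_t(\nu)-1_{[0,t]}(\nu)\ll_k(1+r_1|\nu-t|)^{-k}$. Summing over unit intervals, we deduce \eqref{eq:twisted} from \eqref{eq:smoothed}. \qed

\subsection{Proof of Theorem \ref{thm:weyl} (2)}

For $\xi\in\fp$ with eigenvalues $\xi_1\ge\dots\ge\xi_N$, put $m(\xi)=((\xi_j-\xi_{j'})/2)_{j\le n}$. This map is Lipschitz, even and $\rO(N)$-invariant, and $m(\iota(\mu))$ is a signed permutation of $\mu$. Let $\Omega^*$ be the intersection of $m^{-1}(\Omega)$ with a large ball. Choose a radial $g\ge0$ on $\fp$ of integral $1$, whose Fourier transform is smooth and supported in the unit ball. Put $r=t^{\eta-1}$ and
\[
h=1_{t\Omega^*}*\bigl(r^{\dim X}g(r\,\cdot)\bigr)\in\cH(t,r).
\]
Then $V(h)=t^d\int_\Omega\beta+O(t^{d-\eta/2})$, and $h(\lambda_\pi)-h(\operatorname{Re}\lambda_\pi)\ll_kr(1+|\lambda_\pi|/t)^{-k}$. The same bound holds for $h(\operatorname{Re}\lambda_\pi)-1_{t\Omega}(\mu_\pi)$, unless $\mu_\pi$ is within $t^{1-\eta/2}$ of $\partial(t\Omega)$.

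To count these exceptional $\pi$, repeat the construction with $\Omega$ replaced by the $2t^{-\eta/2}$-neighborhood of its boundary. The resulting $h$ is nonnegative on $\fp$. So \eqref{eq:short} for $\tau^+$ shows that there are $O(t^{d-\eta/2})$ of them of level $K_0$, if $\eta$ is small in terms of $N$. Now \eqref{eq:short} for $\tau$ gives the assertion, with $\eta_0=\eta/2$. \qed

\section{On the leading coefficient and the Sato--Tate law}\label{sec:const}

\subsection{Statement of the theorem}

For $p\notin S$, let $\mathrm{ST}_p$ be $\mathrm{USp}(N)$ in case (I), and $\{g\in\rO(N)\mid\det g=\omega(p)\}$ otherwise. We give it the invariant probability measure.

\begin{theorem}\label{thm:const}
Let $e_K$ be the idempotent of an open compact subgroup $K\subset G(\A_f)$.
\begin{enumerate}[(1)]
\item If $\omega=1$, then $c(e_{\bK})$ is the constant $c_N$ in \eqref{eq:const}.
\item We have $c(e_K)>0$ for every $K$ if $\omega=1$, and for all sufficiently small $K$ in general.
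\item Let $K=K_S\bK^S$ with $c(e_K)>0$. Let $p\to\infty$ and $\log t/\log p\to\infty$, with $\omega(p)$ constant. Then the Satake parameters at $p$ of the $\pi\in\cF(t)$, weighted by $\dim\pi_f^K$, converge in distribution to the eigenvalues of a random element of $\mathrm{ST}_p$.
\end{enumerate}
\end{theorem}

Only finitely many $\omega$ occur at a given level. So \eqref{eq:kala} follows from Theorem~\ref{thm:weyl}(1) and part (2) above.

\subsection{Euler products}

By linearity, we may assume $\tau=\otimes\tau_p$. On $\cA(\Q_p)$, $\cS(\Q_p)$, and the orbits $E+zvv^T$ of $\cR(\Q_p)$, let $m_p$ denote suitable positive multiples of
\[
\frac{dB}{|\det B|^{(N-1)/2}},\qquad\frac{dB}{|\det B|^{(N+1)/2}},\qquad\frac{|z|^{N/2}\,dE\,dv}{|\det B|^{N/2}}.
\]
These measures are invariant under conjugation and under scalars. We unfold \eqref{eq:main} adelically. The rational orbit of $B$ contributes $a_\cC\prod_p\int_{G(\Q_p)\cdot B}\tau_p\,dm_p$ to $\Lambda_{\rm geom}(\tau)$, where $a_\cC>0$ is independent of $B$. For $\cA$ there is one orbit, and for $\cR$ the orbits are scalar multiples of one another. For $\cS$, only forms of Witt index $n$ over $\R$ occur, and the independence is Siegel's mass formula: the Tamagawa number of $\mathrm{SO}(B)$ is $2$.

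The class $\cA$ gives $\Lambda_\cA(\tau)=a_\cA\prod_p\int\tau_p\,dm_p$.

The orbits of $\cR$ are indexed by $z=\pm\prod p^{a_p}$ with $a_p\in\{0,1\}$. By \eqref{eq:central}, the local integral for $z$ is $\omega_p(zp^{-a_p})$ times the one for $p^{a_p}$. Since $\prod_p\omega_p(z)=1$, the sum over $z$ factors. After rescaling the constants, it is
\[
\Lambda_\cR(\tau)=a_\cR\prod_p\int_{\cR(\Q_p)}\tau_p(B)\,\omega_p(z(B))\,dm_p.
\]

For $B\in\cS$, put $\disc B=(-1)^n\det B$, and let $w_p(B)=\pm1$ be the Witt (Clifford) invariant. By the Hasse--Minkowski theorem, the relevant orbits are classified by the discriminant and the signs $w_p$. The only constraints are $\prod_pw_p=1$ and, for even $N$, $\disc B>0$. We detect the first by $\frac12(1+\prod_pw_p)$.

In case (II), $w_p$ is invariant under scalars, and $w_p=1$ means that the Witt index is $n$. The sum over the discriminant factors as for $\cR$. We get $\Lambda_\cS^0+\Lambda_\cS^1$, where, with the same constant and measures for $j=0,1$,
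\[
\Lambda_\cS^j(\tau)=a_\cS\prod_p\int_{\cS(\Q_p)}\tau_p(B)\,\omega_p(\disc B)\,w_p(B)^j\,dm_p.
\]

In case (III), the discriminant is invariant under scalars, and $w_p(zB)=(z,\disc B)_p\,w_p(B)$. By \eqref{eq:central}, the product without $w_p$ vanishes. The product with $w_p$ vanishes unless $\disc B$ is the square class $\Delta$ attached to $\omega$. We are left with
\[
\Lambda_\cS^1(\tau)=a_\cS\prod_p\int_{\disc B=\Delta}\tau_p(B)\,w_p(B)\,dm_p.
\]
By \eqref{eq:Lambda}, the form $\Lambda$ is given in the three cases by
\begin{equation}\label{eq:three}
\text{(I)}\ \ \Lambda_\cA,\qquad\text{(II)}\ \ \Lambda_\cR+\Lambda_\cS^1+(\Lambda_\cS^0-\Lambda_{\rm Eis}),\qquad\text{(III)}\ \ \Lambda_\cR+\Lambda_\cS^1.
\end{equation}

\subsection{The unramified local integrals}

For integers $\kappa_1\le\dots\le\kappa_N$, put $\rho(\kappa)=\frac12\sum_{i<j}(\kappa_j-\kappa_i)$, $|\kappa|=\sum\kappa_i$, and $p^\kappa=\diag(p^{\kappa_i})$. Let $T_\kappa$ be $p^{-\rho(\kappa)}$ times the characteristic function of $\bK_pp^\kappa\bK_p$. Its Satake transform is a Hall--Littlewood polynomial, whose coefficients differ by $O_\kappa(1/p)$ from those of the Schur function $s_\kappa$ \cite[Chapter V]{Mac95}.

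Put $\mathrm{st}(\kappa)=\int_{\mathrm{ST}_p}s_\kappa$. The Cartan--Helgason theorem evaluates it. In case (I), it is $1$ if every entry of $\kappa$ has even multiplicity, and $0$ otherwise. In the other cases, it is $1$ if all $\kappa_i$ are even, $\omega(p)$ if all are odd, and $0$ otherwise.

\begin{lemma}\label{lem:unram}
Let $p\notin S$ be large. If $\tau_p=1_{\bK_p}$ is replaced by $T_\kappa$, then each of $\Lambda_\cA$, $\Lambda_\cR$, $\Lambda_\cS^1$ occurring in \eqref{eq:three} is multiplied by $\mathrm{st}(\kappa)+O_\kappa(p^{-1/2})$. The form $\Lambda_\cS^0$ is multiplied by $\omega(p)^{|\kappa|}+O_\kappa(1/p)$.
\end{lemma}

\begin{proof}
The double coset is a union of $p^{2\rho(\kappa)}(1+O(1/p))$ cosets $\bK_pp^\kappa k$, which are permuted transitively by $B\mapsto k^TBk$. So it suffices to compute $p^{\rho(\kappa)}$ times the integral over the set where $Bp^{-\kappa}\in\bK_p$. We use the three displayed measures without constants.

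For $\cA$ and $\cS$, this set is described by two conditions. First, $\val B_{ij}\ge\max(\kappa_i,\kappa_j)$. Second, for each $a$, the diagonal block where $\kappa_i=a$ has the form $p^aB_a$ with $B_a$ unimodular. Its measure is $p^{-\rho(\kappa)}$ times the probability that independent random matrices $B_a$ are all unimodular. This probability is $0$ if an alternating block has odd size, and $1+O(1/p)$ otherwise. This settles $\Lambda_\cA$ and $\Lambda_\cS^0$.

A symmetric $B$ in this set is equivalent to $\bigoplus_ap^aB_a$, and hence to $B_{\rm ev}\oplus pB_{\rm odd}$, where the blocks are collected by the parity of $a$. The Legendre symbols of the $\det B_a$ are independent, and have mean $O(1/p)$. In case (II), $w_p(B)$ is the Legendre symbol of the discriminant of whichever of $B_{\rm ev},B_{\rm odd}$ has even rank, and $\omega_p(\disc B)=\omega(p)^{|\kappa|}$. In case (III), both ranks must be even, the two symbols must have product $\omega(p)$, and $w_p(B)$ is the symbol of $B_{\rm odd}$. In either case the integral is $O(1/p)$ if both parities occur. If only one occurs, the ratio is $\mathrm{st}(\kappa)+O(1/p)$.

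For $\cR$, let $B=E+zvv^T$ with $a=\val z\in\{0,1\}$. Take $v$ and the $B_{ij}$ with $i<j$ as coordinates. Since $B_{ji}=2zv_iv_j-B_{ij}$, the matrix $Bp^{-\kappa}$ is integral if and only if
\[
\val v_i\ge\lceil(\kappa_i-a)/2\rceil,\qquad\val B_{ij}\ge\kappa_j\quad(i<j).
\]
Where $\val\det B=|\kappa|$, the density is $p^{N(|\kappa|-a)/2}$. The product of this density with the volume of the box is $p^{-\rho(\kappa)-b/2}$, where $b=\#\{i\mid\kappa_i\not\equiv a\bmod2\}$. So only $b=0$ matters. In that case $\det(Bp^{-\kappa})$ is an integral polynomial in the rescaled coordinates. It is nonzero modulo $p$, as one sees by setting $B_{ij}=0$ for $i<j$. Hence it is a unit with probability $1+O(1/p)$. The weight is $\omega(p)^a$, and the assertion for $\Lambda_\cR$ follows.
\end{proof}

\subsection{Cancellation of the Eisenstein term}

Under $\Lambda_\cS^0$ and $\Lambda_{\rm Eis}$, the $p$th Hecke eigenvalue has mean close to $\omega(p)$. A large family of cusp forms cannot have such a bias. We make this precise by Linnik's device of applying the large sieve to a product of short sums.

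\begin{proposition}\label{prop:cancel}
In case {\rm(II)}, we have $\Lambda_\cS^0=\Lambda_{\rm Eis}$.
\end{proposition}

\begin{proof}
Since $S$ is arbitrary, we may take $\tau=\tau_S\otimes1_{\bK^S}$. Put $u=\Lambda_\cS^0(\tau)-\Lambda_{\rm Eis}(\tau)$. Let $a_\pi(p)\in\R$ be the trace of the Satake parameter, which is the eigenvalue of $T_{(0,\dots,0,1)}$. In passing from $\tau$ to $\tau'$, it becomes $a_\pi(p)+\omega(p)$. By Lemma~\ref{lem:unram}, inserting $\omega(p)a_\pi(p)$ multiplies $\Lambda_\cS^0$ and $\Lambda_{\rm Eis}$ by $1+O(p^{-1/2})$, and multiplies $\Lambda_\cR$ and $\Lambda_\cS^1$ by $O(p^{-1/2})$. Inserting $a_\pi(p)^2$ multiplies each of them by $O(1)$.

Let $y=t^\eta$, with $\eta$ so small that the error in \eqref{eq:twisted} is $o(t^d)$ when two primes up to $2y$ are inserted. Fix a large integer $k$. Divide the primes in $[y,2y]$ into $k$ sets $\mathcal P_i$ of comparable size, and put
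\[
b_i(\pi)=\frac1{\#\mathcal P_i}\sum_{p\in\mathcal P_i}\omega(p)a_\pi(p).
\]
In the sums below, $\pi$ runs over the members of $\cF(t)$ with $\pi_f^{K_0}\ne0$. Applying \eqref{eq:twisted} with $\tau$ and with $\tau^+$, we get
\begin{equation}\label{eq:bias}
\sum_\pi\tr\tpi_f(\tau)\,b_1(\pi)=(u+o(1))t^d,\qquad\sum_\pi(b_i(\pi)-b_j(\pi))^2=o(t^d).
\end{equation}

The large sieve \cite[Theorem 1.1 and the remarks after it]{TZ21} states that, for cuspidal representations of $\GL_N$ of analytic conductor at most $Q$,
\[
\sum_\pi\Bigl|\sum_{m\le x,\ (m,q_\pi)=1}a_\pi(m)\alpha_m\Bigr|^2\ll_\varepsilon(Qx)^\varepsilon(x+Q^{N^2+3N})\sum_m|\alpha_m|^2,
\]
where $q_\pi$ is the arithmetic conductor. For our $\pi$ we can take $Q\ll t^N$. The product $b_1\cdots b_k$ is a sum of this type over squarefree $m\le x=(2y)^k$, and $\sum|\alpha_m|^2\ll x^{-1+\varepsilon}$. If $k$ is large, we obtain $\sum_\pi|b_1\cdots b_k|^2\ll t^\varepsilon$ for every $\varepsilon>0$.

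H\"older's inequality now gives $\sum_\pi\min_i|b_i(\pi)|=o(t^d)$. By the second estimate in \eqref{eq:bias}, $\sum_\pi|b_1(\pi)|=o(t^d)$. Since $\tr\tpi_f(\tau)$ is bounded, the first estimate forces $u=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:const}}

(1) Take $\tau=1_\bK$, so that the forms in \eqref{eq:main} are integral and unimodular. A $\Gamma$-class with stabilizer $\Gamma_\sigma$ contributes \eqref{eq:orb} times $\vol(\Gamma_\sigma\bs X^\sigma)$, divided by the order of the kernel of the action of $\Gamma_\sigma$ on $X^\sigma$.

For $N=2n$ there is one alternating class, that of $E_0$. The kernel has order $2$, and $\sigma=-1$ on $\fq$, which has dimension $n^2-1$. The space $X^\sigma$ is the Siegel upper half-space, and its metric is one half of Siegel's. Our volume element is thus $2^{-n}(\det y)^{-n-1}\prod_{i\le j}dx_{ij}\,dy_{ij}$. By \cite{Sie43},
\[
v_n:=\vol(\Sp_{2n}(\Z)\bs X^\sigma)=2^{1-n}\prod_{k=1}^n\pi^{-k}(k-1)!\,\zeta(2k).
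\]
Hence the leading constant is
\[
\frac{v_n}2\cdot\frac{2^{1-n^2}}{(4\pi)^{d/2}(d/2)!}=c_{2n}.
\]

Let $N=2n+1$. Write a unimodular $B\in\cR$ as $E+zvv^T$ with $z$ a squarefree integer. The diagonal entries show that $v$ is integral, and then so is $E$. In a suitable basis, $E=E'\oplus(0)$ and $\det B=zv_N^2\det E'$. So $E'$ is unimodular and $z,v_N=\pm1$. It follows that there are two classes, those of $E_0\oplus(\pm1)$. Each has stabilizer $\Sp_{2n}(\Z)\times\{\pm1\}$, with kernel of order $4$. Compared with the even case, $\sigma$ has on $\fq$ one more eigenvalue $-1$ and $n$ pairs $\pm i$. Therefore $\Lambda_\cR(1_\bK)=2^{-n-1}c_{2n}$.

By Proposition~\ref{prop:cancel}, $\Lambda_\cS^0(1_\bK)=c_{2n}/2$. For odd $p$, unimodular forms have $w_p=1$. So $\Lambda_\cS^1(1_\bK)/\Lambda_\cS^0(1_\bK)$ is the mean of $w_2$ over the unimodular symmetric matrices over $\Z_2$.

Such a form is the sum of a unit form of rank one and an even unimodular form of rank $2n$. The latter is either hyperbolic, or hyperbolic plus $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$, and accordingly $w_2=1$ or $-1$. In other words, $w_2$ is the sign given by the Arf invariant of $x\mapsto\frac12B(x,x)\bmod2$ on the symplectic space $\{x\in\mathbb F_2^N\mid B(x,x)=0\}$. Changing the diagonal entries of $B$ by even numbers adds an arbitrary linear form to this quadratic form. Of the $2^{2n}$ resulting forms, $2^{n-1}(2^n+1)$ have Arf invariant zero. So the mean is $2^{-n}$, and $\Lambda_\cS^1(1_\bK)=2^{-n-1}c_{2n}$. Now \eqref{eq:three} gives $c(e_\bK)=2^{-n}c_{2n}$.

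(2) For $\omega=1$, this follows from (1), since $K$ is conjugate to a subgroup of $\bK$. In case (II) with $\omega\ne1$, twist the forms of level one by $\omega$.

In case (III), suppose $2\in S$. For $p\in S$, choose a nonempty compact open subset of $\{B\in\cS(\Q_p)\mid\disc B=\Delta\}$ that is stable under $\Z_p^\times$. Let $\tau_p$ equal $w_p$ on this subset, and vanish on the rest of $\cS(\Q_p)$ and on $\cR(\Q_p)$. This is compatible with \eqref{eq:central}. With $\tau^S=1_{\bK^S}$, we get $\Lambda(\tau)=\Lambda_\cS^1(\tau)>0$. By \eqref{eq:twisted}, the number of $\pi\in\cF(t)$ with $\pi_f^{K_0}\ne0$ is then $\gg t^d$.

(3) Choose $\tau_S$ with $\tr\tpi_S(\tau_S)=\dim\pi_S^{K_S}$. Combine \eqref{eq:twisted}, \eqref{eq:three}, Lemma~\ref{lem:unram} and Proposition~\ref{prop:cancel}. They show that the weighted mean over $\cF(t)$ of $s_\kappa$, evaluated at the Satake parameter, is
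\[
\mathrm{st}(\kappa)+O_\kappa\bigl(p^{-1/2}+p^{A_\kappa}t^{-1/2}\bigr).
\]
The characteristic polynomial of the Satake parameter has real coefficients, because $\pi$ is unitary and self-dual. Every monomial in these coefficients is a linear combination of the $s_\kappa$. So all their joint moments converge to those for $\mathrm{ST}_p$. The limiting distribution has compact support, and convergence in distribution follows. \qed

\begin{remark}
Formula \eqref{eq:const} gives $c_2=1/48$ and $c_3=1/96$. The modular group has about $R^2/12$ Maass cusp forms with spectral parameter at most $R$, and half of them are even. The even forms have $\nu^2\le2R^2$, which gives $c_2$. The symmetric square lifts of all of them are spherical and have $\nu^2\le8R^2$, which gives $c_3$.
\end{remark}

\begin{thebibliography}{Wak26}

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

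\bibitem[DGG]{DGG} R. Dalal and M. Gerbelli-Gauthier, \emph{Root number equidistribution for self-dual automorphic representations on $GL_N$}, arXiv:2410.01976.

\bibitem[Don76]{Don76} H. Donnelly, \emph{Spectrum and the fixed point sets of isometries. I}, Math. Ann. 224 (1976).

\bibitem[FL17]{FL17} T. Finis and E. Lapid, \emph{On the analytic properties of intertwining operators I: global normalizing factors}, Bull. Iranian Math. Soc. 43 (2017).

\bibitem[FM21]{FM21} T. Finis and J. Matz, \emph{On the asymptotics of Hecke operators for reductive groups}, Math. Ann. 380 (2021).

\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[H\"or68]{Hor68} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).

\bibitem[H\"or85]{Hor85} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

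\bibitem[Kal14]{Kal14} V. Kala, \emph{Density of self-dual automorphic representations of $GL_n(\A_\Q)$}, Ph.D. thesis, Purdue University, 2014, arXiv:1406.0385.

\bibitem[LW13]{LW13} J.-P. Labesse and J.-L. Waldspurger, \emph{La formule des traces tordue d'apr\`es le Friday Morning Seminar}, CRM Monogr. Ser. 31, 2013.

\bibitem[LM09]{LM09} E. Lapid and W. M\"uller, \emph{Spectral asymptotics for arithmetic quotients of $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$}, Duke Math. J. 149 (2009).

\bibitem[Mac95]{Mac95} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.

\bibitem[MT21]{MT21} J. Matz and N. Templier, \emph{Sato--Tate equidistribution for families of Hecke--Maass forms on $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$}, Algebra Number Theory 15 (2021).

\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

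\bibitem[M\"ul07]{Mul07} W. M\"uller, \emph{Weyl's law for the cuspidal spectrum of $\mathrm{SL}_n$}, Ann. of Math. 165 (2007).

\bibitem[MS04]{MS04} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).

\bibitem[MW26]{MW26} W. M\"uller and S. Wakatsuki, \emph{On the absolute convergence of the spectral side of the twisted trace formula}, arXiv:2607.18870.

\bibitem[Rog88]{Rog88} J. Rogawski, \emph{Trace Paley--Wiener theorem in the twisted case}, Trans. Amer. Math. Soc. 309 (1988).

\bibitem[ST16]{ST16} S. W. Shin and N. Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, Invent. Math. 203 (2016).

\bibitem[Sie43]{Sie43} C. L. Siegel, \emph{Symplectic geometry}, Amer. J. Math. 65 (1943).

\bibitem[TW]{TW} Y. Takanashi and S. Wakatsuki, \emph{Asymptotic behavior for twisted traces of self-dual and conjugate self-dual representations of $\GL_n$}, arXiv:2402.11945.

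\bibitem[TZ21]{TZ21} J. Thorner and A. Zaman, \emph{An unconditional $\GL_n$ large sieve}, Adv. Math. 378 (2021).

\bibitem[Wak26]{Wak26} S. Wakatsuki, \emph{On the continuity of the geometric side of the twisted trace formula}, arXiv:2611.19744.

\end{thebibliography}

\end{document}
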